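\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,fullpage,hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Grad}{\operatorname{Grad}}
\newcommand{\Filt}{\operatorname{Filt}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gr}{\mathrm{gr}}
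\newcommand{\ev}{\mathrm{ev}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\nil}{\mathrm{nil}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\defterm}[1]{\textbf{\emph{#1}}}

\begin{document}

\title{Cohomological Hall algebras, classical moduli stacks and pencils of d-critical structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cohomological Hall algebra of a 3-Calabi--Yau category and the Donaldson--Thomas sheaf of a $(-1)$-shifted symplectic stack are constructed from derived data. We prove that, for stacks satisfying the existence part of the valuative criterion, both are determined by the classical moduli stack, up to the choice of an orientation. This lifts Behrend's theorem on numerical invariants to sheaves, stacks and Hall algebras. We also show that the nilpotent cohomological Hall algebra of a quiver with potential depends only on its Jacobi algebra.
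\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

\subsection*{Behrend's theorem and Donaldson--Thomas sheaves}

Cohomological Donaldson--Thomas (DT) theory is one of the principal applications of shifted symplectic geometry \cite{PTVV,CS}. A $(-1)$-shifted symplectic structure on a derived Artin stack induces a \emph{d-critical structure} $s$ on its classical truncation $\cX$ \cite{Joyce,BBJ,BBBBJ}. Once an orientation $o$ is chosen, the vanishing cycles of local potentials glue to a perverse sheaf $\varphi_{\cX,s,o}$ \cite{BBDJS,BBBBJ,KiemLi}. On a proper scheme its Euler characteristic is the numerical DT invariant.

Behrend \cite{Behrend} discovered that this number depends only on the scheme, and not on the obstruction theory used to define it. The construction of the sheaf uses $s$ in an essential way. It is shown in \cite[Theorem 4.2]{BBDJS} that the vanishing cycles of a function are determined by its restriction to the third-order thickening of the critical locus. When a moduli space carries d-critical structures of different origins, their sheaves have been compared by proving that the structures agree; see e.g.\ \cite{RicolfiSavvas,KatzShi}.

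Our first result shows that Behrend's phenomenon persists for sheaves and for stacks. Call a stack \emph{complete} if it satisfies the existence part of the valuative criterion (Definition \ref{df:complete}). Examples are proper schemes, stacks with a proper good moduli space, and the stack of all coherent sheaves on a projective variety.

\begin{maintheorem}[Proposition \ref{prop:paths}, Theorem \ref{thm:transport}]\label{main:sheaf}
Let $s_0,s_1$ be d-critical structures on a complete stack $\cX$. There is an equivalence $o_0\mapsto o_1$ between their groupoids of orientations, and there are isomorphisms of perverse sheaves
\[\varphi_{\cX,s_0,o_0}\cong\varphi_{\cX,s_1,o_1}.\]
\end{maintheorem}

The two structures may come from unrelated derived enhancements. The same statement holds for compact analytic spaces, so it applies to analytic d-critical structures such as those of \cite{Toda}. Some global hypothesis is needed: the conclusion fails for a nonreduced curve with support $\Gm$ (Example \ref{ex:sharp}).

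\subsection*{Cohomological Hall algebras}

Let $\cM$ be the moduli stack of objects in an abelian category, equipped with a d-critical structure $s$ that is additive under direct sums. Given an orientation compatible with direct sums, the DT cohomology $\cH(\cM,s,o)$ carries a Hall product. It was defined for quivers with potential by Kontsevich and Soibelman \cite{KoSo}, and for 3-Calabi--Yau categories by Kinjo, Park and Safronov \cite{KPS}; see also \cite{Descombes}. Our main result is that the product is classical as well.

\begin{maintheorem}[Theorem \ref{thm:hall}]\label{main:hall}
Let $s_0,s_1$ be additive d-critical structures on a complete moduli stack $\cM$ as in Section \ref{sect:hall}. There is an equivalence $o_0\mapsto o_1$ between their groupoids of orientation data, and there are isomorphisms of algebras
\[\cH(\cM,s_0,o_0)\cong\cH(\cM,s_1,o_1).\]
\end{maintheorem}

In particular, the cohomological Hall algebras of semistable sheaves on a projective Calabi--Yau threefold are determined by the classical stack of such sheaves and its direct sum map. The derived structure and the Calabi--Yau structure are needed only to know that an additive d-critical structure exists. We deduce Theorem \ref{main:hall} from a statement about Hall induction on arbitrary stacks (Proposition \ref{prop:induction}).

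\subsection*{Quivers with potential}

Let $Q$ be a finite quiver and $W$ a potential, that is, a finite linear combination of cycles of length at least $3$. Write $\widehat{\Jac}(W)$ for the completed Jacobi algebra and $\cH^{\nil}(Q,W)$ for the critical cohomological Hall algebra of nilpotent representations. The noncommutative Mather--Yau theorem of Hua and Zhou \cite{HuaZhou} recovers a Jacobi-finite potential, up to a change of variables, from its Jacobi algebra together with the class of $W$ in $HH_0$. This class turns out to be invisible to the Hall algebra.

\begin{maintheorem}[Theorem \ref{thm:quiver}]\label{main:quiver}
Suppose that an isomorphism $\widehat{\Jac}(W_1)\cong\widehat{\Jac}(W_0)$ fixes the vertices and sends each arrow to a finite linear combination of paths. Then $\cH^{\nil}(Q,W_0)\cong\cH^{\nil}(Q,W_1)$ as algebras.
\end{maintheorem}

The finiteness condition is automatic if the completed algebras are finite-dimensional, or if the isomorphism comes from an isomorphism of the uncompleted algebras.

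\subsection*{Deformation to the normal cone}

The critical locus of $f\colon U\to\C$ is the intersection of two Lagrangians in $T^*U$: the zero section and the graph of $df$. In the deformation to the normal cone of the first, studied for general shifted Lagrangians in \cite{CS}, the second degenerates to the normal cone of the critical scheme. Behrend's theorem rests on this degeneration.

We apply it to the pencil $s_t=(1-t)s_0+ts_1$. Completeness ensures that all but countably many members of the pencil are d-critical. If $F(x,t)$ is a local potential for the pencil, the limit of the rescaled graphs of $dF$ has no $dt$-component. The vanishing cycles are therefore locally constant in $t$. We then show that the resulting parallel transport respects orientations, gluing, Thom--Sebastiani isomorphisms and hyperbolic localization.

The local ingredients come from singularity theory, and we claim no originality for them. Joining two functions with the same ideal by a line is the method of Mather and Yau \cite{MatherYau}; see \cite{GaffneyHauser} for non-isolated singularities. The estimate in Lemma \ref{lm:estimate} is an instance of Teissier's integral dependence condition for equisingularity \cite{Teissier}. DT sheaves in general families are the subject of \cite{KKPS}.

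Our isomorphisms depend on a path in the pencil, so they are not canonical. We make no assertion about mixed Hodge structures or categories of matrix factorizations.

\section{Preliminaries}

All stacks are quasi-separated Artin stacks over $\C$ with affine stabilizers, covered by countably many open substacks of finite type. Sheaves have rational coefficients and are taken in the analytic topology. Functors between categories of sheaves are derived.

\subsection{D-critical structures}

We recall what we need from \cite{Joyce}. A scheme or analytic space $X$ carries a sheaf of $\C$-vector spaces $\cS^0_X$, contravariant in $X$. For a local closed embedding $X\subset U$ into a smooth space, with ideal $I$, it is given by
\[\cS^0_X=\{f\in\cO_U\mid df\in I\Omega^1_U,\ f|_{X^{\red}}=0\}/I^2.\]
Thus the Jacobian ideal $J(f)$ of any representative of a section is contained in $I$.

A \defterm{critical chart} for a section $s$ is a local embedding together with a representative $f$ such that $J(f)=I$. We denote it by $(U,f)$, and keep writing $X$ for the open subset embedded in $U$. The section $s$ is a \defterm{d-critical structure} if $X$ is covered by critical charts.

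\begin{prop}[{\cite[Propositions 2.7 and 2.8]{Joyce}}]\label{prop:joyce}
Let $s\in\Gamma(X,\cS^0_X)$ and $x\in X$.
\begin{enumerate}
\item Suppose $f$ represents $s$ on an embedding with $\dim U=\dim T_xX$. Then $s$ is d-critical near $x$ if and only if $J(f)=I$ near $x$.
\item Suppose $p\colon Y\to X$ is smooth and $p(y)=x$. Then $s$ is d-critical near $x$ if and only if $p^*s$ is d-critical near $y$.
\end{enumerate}
\end{prop}

A d-critical structure on a stack is a compatible collection of d-critical structures on the schemes smooth over it.

A \defterm{stabilization} of $(U,f)$ is a chart $(U\times\C^k,f+z_1^2+\dots+z_k^2)$. A \defterm{stable isomorphism} between two charts is a local analytic isomorphism between stabilizations that preserves the functions and is the identity on $X$.

The canonical bundle $K_{X,s}$ is a line bundle on $X^{\red}$. It is identified with $K_U^{\otimes2}$ on each chart, and stable isomorphisms act through the squares of their Jacobian determinants. An \defterm{orientation} $o$ is a square root of $K_{X,s}$. On a chart, we denote by $o_U$ the sign local system of isomorphisms between the two square roots $o$ and $K_U$. For smooth $p\colon Y\to X$ one has $K_{Y,p^*s}\cong p^*K_{X,s}\otimes K_{Y/X}^{\otimes 2}$. An orientation of a stack is a compatible collection of orientations of the schemes smooth over it.

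\subsection{Donaldson--Thomas sheaves}

For a holomorphic function $f$ on a complex manifold $U$, put
\[\cF_f=R\Gamma_{\{\Re f\geq0\}}\Q_U.\]
For a holomorphic map $g\colon V\to U$ and a second function $f'$ on $U'$, there are natural morphisms
\begin{align}
g^*\cF_f&\longrightarrow\cF_{f\circ g},\label{eq:pull}\\
\cF_f\boxtimes\cF_{f'}&\longrightarrow\cF_{f\boxplus f'}.\label{eq:prod}
\end{align}
These are the pullback and the external product in cohomology with supports. The first is transitive in $g$, commutes with the second, and is an isomorphism when $g$ is a submersion.

For a critical chart, $\varphi(U,f)=\cF_f|_X[\dim U]$ is the perverse sheaf of vanishing cycles. On critical loci \eqref{eq:prod} is the Thom--Sebastiani isomorphism \cite{Massey}. In particular, a generator of $\varphi(\C,z^2)$ identifies the sheaves of a chart and of its stabilizations.

\begin{thm}[{\cite[Theorems 5.4 and 6.9]{BBDJS}, \cite[Section 4]{BBBBJ}, \cite[Section 4]{KPS}}]\label{thm:DT}
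An oriented d-critical scheme or analytic space carries a perverse sheaf $\varphi_{X,s,o}$, identified on each chart with $\varphi(U,f)\otimes o_U$. It has the following properties.
\begin{enumerate}
\item If two charts are related by a stable isomorphism, the comparison of the two identifications is induced by stabilization and by \eqref{eq:pull}.
\item For $p\colon Y\to X$ smooth of relative dimension $d$ there is an isomorphism $p^*\varphi_X[d]\cong\varphi_Y$. If $p$ extends to a submersion of charts, it is induced by \eqref{eq:pull}. These isomorphisms define $\varphi_{\cX,s,o}$ for a stack by descent.
\item There is an isomorphism $\varphi_{\cX}\boxtimes\varphi_{\cX'}\cong\varphi_{\cX\times\cX'}$, induced on products of charts by \eqref{eq:prod}.
\end{enumerate}
\end{thm}

Here and below we suppress normalizing constants that depend only on dimensions. They do not vary in families and do not affect our arguments.

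\subsection{Hall induction}\label{sect:induction}

For a stack $\cX$, consider the classical mapping stacks $\Grad\cX=\operatorname{Map}(B\Gm,\cX)$ and $\Filt\cX=\operatorname{Map}([\bA^1/\Gm],\cX)$. They come with a forgetful map $u\colon\Grad\cX\to\cX$ and a correspondence
\[\Grad\cX\xleftarrow{\ \gr\ }\Filt\cX\xrightarrow{\ \ev\ }\cX.\]

The local model is a smooth affine $\Gm$-scheme $U$ with fixed locus $U^0$ and attracting locus $U^+$. Let $p\colon U^+\to U$ be the inclusion and $q\colon U^+\to U^0$ the limit map, an affine space bundle of rank $r$. For an invariant function $f$ with restriction $f^0$ to $U^0$, we have $f\circ p=f^0\circ q$. So \eqref{eq:pull} and the trace map of $q$ give
\begin{equation}\label{eq:zeta}
\zeta_f\colon q_!p^*\cF_f\longrightarrow q_!\cF_{f\circ p}\cong q_!q^*\cF_{f^0}\cong\cF_{f^0}[-2r].
\end{equation}

\begin{thm}[{\cite{KPS}, see also \cite{Descombes}}]\label{thm:KPS}
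Let $(\cX,s,o)$ be an oriented d-critical stack. Then $u^*s$ is d-critical, it has an induced orientation $o^{\gr}$, and there is an isomorphism
\[\zeta\colon\gr_!\ev^*\varphi_{\cX,s,o}[\delta]\xrightarrow{\ \sim\ }\varphi_{\Grad\cX,u^*s,o^{\gr}},\]
where $\delta$ is locally constant. These constructions are compatible with smooth pullback. If $(U,f)$ is an invariant chart of an affine $\Gm$-scheme $X$, then $o^{\gr}_{U^0}=o_U|_{X^0}$, with transition maps induced by equivariant stable isomorphisms, and $\zeta$ is induced by \eqref{eq:zeta}.
\end{thm}

In an equivariant stabilization $\Gm$ may act orthogonally on $\C^k$. The fixed loci $X^0$, for smooth morphisms $[X/\Gm]\to\cX$ with $X$ affine, form a smooth cover of $\Grad\cX$. So the local description determines $o^{\gr}$ and $\zeta$. On an invariant chart, $\delta$ is the number of positive weights minus the number of negative weights of $TU$. Taking a chart of minimal dimension shows that it does not depend on $s$.

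\section{Pencils of d-critical structures}

Throughout this section $s_0$ and $s_1$ are d-critical structures on the same space or stack, and
\[s_t=(1-t)s_0+ts_1\qquad(t\in\C).\]
We first show that most $s_t$ are d-critical, and then compare their charts.

\subsection{Degenerate members}

Let $f_0,f_1$ represent $s_0,s_1$ on an embedding $X\subset U$. Put $f_t=(1-t)f_0+tf_1$ and $F(x,t)=f_t(x)$. Let $J_U(F)\subset I\cO_{U\times\C}$ be the ideal generated by the derivatives of $F$ along $U$. By Nakayama's lemma, the following conditions on $(x,t)\in X\times\C$ are equivalent:
\begin{itemize}
\item $J(f_t)=I$ near $x$;
\item the derivatives of $f_t$ span $I/\fm_xI$;
\item $J_U(F)=I\cO_{U\times\C}$ near $(x,t)$.
\end{itemize}
For fixed $x$, the second condition is the surjectivity of a matrix depending linearly on $t$. If it holds for one $t$, it holds for all but finitely many.

\begin{lem}\label{lm:closed}
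The pairs $(x,t)$ such that $s_t$ is not d-critical near $x$ form a closed substack $\Delta\subset\cX\times\bA^1$.
\end{lem}
\begin{proof}
By Proposition \ref{prop:joyce}(2) we may assume that $\cX$ is a scheme. Let $(x,t)\notin\Delta$, and choose an embedding of minimal dimension at $x$. By Proposition \ref{prop:joyce}(1), the coherent sheaf $I\cO_{U\times\C}/J_U(F)$ vanishes at $(x,t)$. It therefore vanishes on a Zariski neighborhood, which is disjoint from $\Delta$.
\end{proof}

\begin{df}\label{df:complete}
A stack $\cX$ is \defterm{complete} if, for every discrete valuation ring $R$ over $\C$ with fraction field $K$, every $K$-point of $\cX$ extends over some valuation ring dominating $R$, after a field extension if necessary.
\end{df}

\begin{ex}
A stack with a proper good moduli space is universally closed \cite[Theorem 4.16]{Alper}, hence complete. The stack of coherent sheaves on a projective variety $Y$ is also complete: extend a sheaf on $Y_K$ to a coherent sheaf on $Y_R$ and divide by its $R$-torsion.
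\end{ex}

\begin{df}
An \defterm{admissible path} is a path $\gamma\colon[0,1]\to\C$ from $0$ to $1$ such that $s_{\gamma(\tau)}$ is d-critical for every $\tau$.
\end{df}

\begin{prop}\label{prop:paths}
An admissible path exists in each of the following cases.
\begin{enumerate}
\item $\cX$ is a complete stack.
\item $\cX$ is a compact analytic space.
\item $\cX$ is a scheme with a $\Gm$-action, its fixed locus is proper, every orbit closure meets the fixed locus, and $s_0,s_1$ are homogeneous of the same weight.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Lambda\subset\C\setminus\{0,1\}$ be the set of $t$ for which $s_t$ is not d-critical. The complement of a countable subset of $\C$ is path connected, so it suffices to prove that $\Lambda$ is countable.

(1) Let $\cX'\subset\cX$ be open and of finite type. The image of $\Delta\cap(\cX'\times\bA^1)$ in $\bA^1$ is constructible. Suppose it is infinite. Then $\Delta$ has a point over a finite extension $K$ of $\C(t)$ whose second coordinate is $t$. Choose a discrete valuation ring $R\subset K$ with fraction field $K$ whose maximal ideal contains $t$. By completeness the first coordinate extends over a valuation ring dominating $R$. Since $\Delta$ is closed, we obtain a point of $\Delta$ over $t=0$. This is impossible, as $s_0$ is d-critical. So the image is finite, and countably many $\cX'$ cover $\cX$.

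(2) We check that $\Delta$ is locally a closed analytic subset. Choose an embedding of minimal dimension at $x$. By Proposition \ref{prop:joyce}(1), $f_0$ gives a chart near $x$. Let $a_1,\dots,a_m$ generate $I$. We claim that, for $y$ near $x$, the section $s_t$ is d-critical near $y$ if and only if
\[f_{t,c}=f_t+\sum c_{ij}a_ia_j\]
gives a chart near $y$ for some constants $c_{ij}$. One direction is clear. For the other, take a submanifold $U'\subset U$ containing $X$ near $y$, with $T_yU'=T_yX$. It is cut out by elements $z_1,\dots,z_k\in I$ that form part of a coordinate system. By Proposition \ref{prop:joyce}(1), the derivatives of $f_{t,c}$ along $U'$ generate $I/(z)$. They lie in $\fm_y^2$, so they span the kernel of $I/\fm_yI\to\fm_y/\fm_y^2$. For general $c$ the Hessian of $f_{t,c}$ in the $z$-directions is nondegenerate, so the remaining derivatives span the image of this map. This proves the claim.

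Thus $\Delta$ is locally the intersection, over all $c$, of the supports of the coherent sheaves $I\cO/J_U(f_{t,c})$, and so it is analytic. By Remmert's theorem its image $\Lambda$ is a proper analytic subset of $\C$, hence countable.

(3) Each fiber of $\Delta\to\bA^1$ is closed and invariant, so it meets the fixed locus if it is nonempty. Hence $\Lambda$ is the image of a closed subscheme of $\cX^{\Gm}\times\bA^1$. It is closed in $\bA^1$ and does not contain $0$, so it is finite.
\end{proof}

\subsection{Charts for a pencil}

Fix an admissible path $\gamma$ on a scheme or analytic space $X$.

\begin{df}
A \defterm{pencil chart} is a pair $(U,F)$ as above such that $(U,f_{\gamma(\tau)})$ is a critical chart for every $\tau$.
\end{df}

Pencil charts cover $X$. Indeed, an embedding of minimal dimension at $x$ satisfies the required condition at $x$ for every $\tau$. The condition is open and $[0,1]$ is compact, so it holds on a neighborhood of $x$.

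If $\Gm$ acts on an affine $X$, fixing $x$, $s_0$ and $s_1$, we may take the embedding to be equivariant and replace $f_0,f_1$ by their weight zero parts. The locus where the condition holds is then invariant.

\begin{lem}\label{lm:moser}
Let $(U,F)$ and $(V,G)$ be pencil charts containing $x$, and let $t_0$ be a point of $\gamma$. Near $(x,t_0)$ there is a stable isomorphism between $(U,f_t)$ and $(V,g_t)$ that depends holomorphically on $t$. If the charts are invariant and $x$ is fixed, it can be chosen to be equivariant.
\end{lem}
\begin{proof}
Stabilize so that $\dim U=\dim V$. Two embeddings of the germ $(X,x)$ into manifolds of the same dimension are isomorphic, so we may assume $U=V$. Then $G-F\in I^2\cO_{U\times\C}$.

Put $F_v=F+v(G-F)$. We have $J_U(F_v)\subset I\cO$. Equality holds at $(x,t_0)$ for $v=0,1$, hence for all $v$ outside a finite set. Near any such $(x,t_0,v)$ we have $G-F\in I\cdot J_U(F_v)$. So there is a vector field $\xi$ along $U$, holomorphic in all the variables and with coefficients in $I\cO$, such that
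\[(\partial_v+\xi)F_v=0.\]
The flow of $\partial_v+\xi$ preserves $t$ and restricts to the identity on $X$. It identifies the germs of $F_v$ for nearby values of $v$. The complement of a finite set in $\C$ is connected, so the claim follows.

In the equivariant case, the Hessians at $(x,t_0)$ make $T_xU/T_xX$ and $T_xV/T_xX$ into orthogonal representations. Stabilize $U$ by the second and $V$ by the first. The two embeddings are then equivariantly isomorphic. The argument above applies after averaging $\xi$ over the unit circle.
\end{proof}

\subsection{Orientations}

By Lemma \ref{lm:moser}, the transition functions of $K_{X,s_t}$ between pencil charts depend continuously on $t$. So these bundles form a topological line bundle $K_\gamma$ on $X\times[0,1]$. An \defterm{orientation along $\gamma$} is a square root of $K_\gamma$. It gives a sign local system $o_U$ on the product of each pencil chart with $[0,1]$.

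If $Y\to X$ is smooth, pencil charts of $X$ pull back locally to pencil charts of $Y$. On such charts the comparison of canonical bundles does not involve $t$. The definition therefore extends to stacks.

\begin{prop}\label{prop:orientations}
For every $\tau\in[0,1]$, restriction is an equivalence from the groupoid of orientations along $\gamma$ to the groupoid of orientations of $s_{\gamma(\tau)}$.
\end{prop}
\begin{proof}
Square roots of a line bundle are the sections of a $\mu_2$-gerbe. This gerbe is the same for continuous and holomorphic square roots. On a scheme it has the same sections as its algebraic counterpart, by the comparison theorem for cohomology with finite coefficients. The inclusion $X\times\{\tau\}\subset X\times[0,1]$ is a homotopy equivalence, so it induces an equivalence on sections. This is compatible with smooth pullback, and the case of stacks follows by descent.
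\end{proof}

\section{Parallel transport}

In this section we construct an isomorphism between the DT sheaves at the ends of an admissible path.

\subsection{Vanishing cycles in a pencil}

\begin{lem}\label{lm:estimate}
Let $a_1,\dots,a_m$ generate the ideal $I$ of $X\subset U$. Suppose that $dg\in I\Omega^1_U$ and that $g$ vanishes on $X^{\red}$. Then $|g(x)|/\sum|a_i(x)|\to0$ as $x\notin X$ tends to a point of $X$.
\end{lem}
\begin{proof}
We may assume that $U$ is connected and $I\neq0$. Choose a proper modification $\pi\colon\widetilde U\to U$ with $\widetilde U$ smooth and $I\cO_{\widetilde U}=\cO(-\sum m_EE)$, where $m_E>0$.

Let $z$ be a local equation of $E$ at a general point. Since $\pi^*g$ vanishes on $E$, we have
\[\operatorname{ord}_E\pi^*g-1=\operatorname{ord}_E\partial_z(\pi^*g)\geq m_E.\]
So the quotient of $\pi^*g$ by a local generator of $I\cO_{\widetilde U}$ is holomorphic and vanishes on $\pi^{-1}(X)$. The claim follows because $\pi$ is proper.
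\end{proof}

\begin{prop}\label{prop:constant}
Let $F=(1-t)f_0+tf_1$, and let $\Omega\subset U\times\C$ be the open set on which $J_U(F)=I\cO$. On $\Omega\cap(X\times\C)$ the following statements hold.
\begin{enumerate}
\item The cohomology sheaves of $\cF_F|_{X\times\C}$ are locally constant along each line $\{x\}\times\C$.
\item The morphism $\cF_F|_{X\times\{t\}}\to\cF_{f_t}|_X$ given by \eqref{eq:pull} is an isomorphism.
\end{enumerate}
\end{prop}
\begin{proof}
We work on $\Omega$ and use the microsupport $SS$ of \cite{KS}. Put $h=\Re F$. This function vanishes on $X\times\C$ and has no critical points elsewhere. Let $\Sigma\subset T^*\Omega$ be the closure of the set of real multiples of $dh$.

The sheaf $\Q_{\{h<0\}}$ is the filtered colimit of the sheaves $\Q_{\{h<-\epsilon\}}$ for $\epsilon>0$. Their microsupports lie in $\Sigma$ by \cite[Proposition 5.3.3]{KS}, so $SS(\Q_{\{h<0\}})\subset\Sigma$ by \cite[Exercise V.7]{KS}. The same applies to $\Q_{\{h>0\}}$. Consider the triangles
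\[\cF_F\to\Q_\Omega\to R\mathcal Hom(\Q_{\{h<0\}},\Q_\Omega),\qquad \Q_{\{h>0\}}\to\cF_F\to(\cF_F)_{\{h=0\}}.\]
Together with \cite[Proposition 5.4.2]{KS}, they show that $\cF_F$ and $(\cF_F)_{\{h=0\}}$ have microsupport in $\Sigma$.

Now apply Lemma \ref{lm:estimate} to $g=f_1-f_0=\partial_tF$. The derivatives of $F$ along $U$ generate $I\cO$, so
\[|\partial_tF|=o(|d_UF|)\]
near every point of $\Omega\cap(X\times\C)$. Hence every covector in $\Sigma$ over $X\times\C$ has zero component in the $t$-direction.

The complex $(\cF_F)_{\{h=0\}}$ vanishes at regular points of $h$, so it is the extension by zero of $\cF_F|_{X\times\C}$. Statement (1) now follows from \cite[Proposition 5.4.5]{KS}.

The inclusion $i\colon U\times\{t\}\to U\times\C$ is noncharacteristic for $\cF_F$ near $X\times\{t\}$. There we have $i^*\cF_F\cong i^!\cF_F[2]$ by \cite[Proposition 5.4.13]{KS}. Since $i^!$ commutes with cohomology with supports and $i^!\Q[2]=\Q$, this proves (2).
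\end{proof}

\subsection{Transport of Donaldson--Thomas sheaves}

Let $Y$ be a locally compact space. The pullback functor $D^+(Y)\to D^+(Y\times[0,1])$ is fully faithful. Its essential image consists of the complexes whose cohomology sheaves are locally constant on each segment $\{y\}\times[0,1]$ \cite[Proposition 2.7.8]{KS}. We call these complexes \defterm{horizontal}.

The restrictions of a horizontal complex to the slices $Y\times\{\tau\}$ are canonically isomorphic. We refer to these isomorphisms as \defterm{parallel transport}. They have two properties that we will use repeatedly.
\begin{itemize}
\item The restrictions to the slices of any morphism between horizontal complexes commute with parallel transport.
\item Tensor products, and the functors $(g\times id)^*$ and $(g\times id)_!$ for a map $g$ of spaces, preserve horizontal complexes and parallel transport.
\end{itemize}

\begin{thm}\label{thm:transport}
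Let $\gamma$ be an admissible path on a stack or analytic space $\cX$, and let $(o_\tau)$ be an orientation along $\gamma$. There is a unique isomorphism
\[T_\gamma\colon\varphi_{\cX,s_0,o_0}\xrightarrow{\ \sim\ }\varphi_{\cX,s_1,o_1}\]
which, on every pencil chart $(U,F)$ of a space $X$ smooth over $\cX$, is the parallel transport of
\[\Phi(U,F)=(id\times\gamma)^*(\cF_F|_{X\times\C})\otimes o_U[\dim U].\]
\end{thm}
\begin{proof}
By Proposition \ref{prop:constant}, the complex $\Phi(U,F)$ is horizontal, and its restriction to the slice at $\tau$ is identified with $\varphi_{X,s_{\gamma(\tau)},o_\tau}$. Morphisms of perverse sheaves satisfy smooth descent. So we only have to check that the resulting local isomorphisms are compatible.

First let $(U,F)$ and $(V,G)$ be pencil charts of the same space containing $x$. For each $\tau$, Theorem \ref{thm:DT} provides a comparison isomorphism
\[c_\tau\colon\Phi(U,F)|_\tau\longrightarrow\Phi(V,G)|_\tau.\]
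Fix $\tau_0$, and choose a holomorphic family of stable isomorphisms near $(x,\gamma(\tau_0))$ as in Lemma \ref{lm:moser}. Regard it as a stable isomorphism between the functions $F$ and $G$ on the total spaces. The Thom--Sebastiani isomorphisms for $F\boxplus\sum z_i^2$ and $G\boxplus\sum z_i^2$, together with \eqref{eq:pull}, give an isomorphism
\[c\colon\Phi(U,F)\longrightarrow\Phi(V,G)\]
near $(x,\tau_0)$. Here the sign local systems are compared by the Jacobian determinant along the fibers over $\C$.

The restriction to a slice is an instance of \eqref{eq:pull}, which is transitive and commutes with \eqref{eq:prod}. By Theorem \ref{thm:DT}(1), the restriction of $c$ to the slice at $\tau$ is therefore $c_\tau$. So the $c_\tau$ commute with parallel transport near $(x,\tau_0)$. Finitely many such neighborhoods cover $\{x\}\times[0,1]$. Hence the two charts define the same isomorphism near $x$. This proves the theorem for schemes and analytic spaces.

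Now let $Y\to X$ be smooth. Locally it is the base change of a submersion $g\colon V\to U$, where $(U,F)$ is a pencil chart of $X$. Then $(V,F\circ(g\times id))$ is a pencil chart of $Y$. The morphism \eqref{eq:pull} for $g\times id$ gives a morphism of horizontal complexes, whose restrictions to the slices are the isomorphisms of Theorem \ref{thm:DT}(2). So $T_\gamma$ commutes with smooth pullback, and it descends to stacks.
\end{proof}

Propositions \ref{prop:paths} and \ref{prop:orientations} and Theorem \ref{thm:transport} together prove Theorem \ref{main:sheaf}.

\begin{ex}\label{ex:sharp}
Let $U=\Gm\times\bA^1$ with coordinates $(y,z)$. The functions $z^3$ and $yz^3$ have the same critical scheme $X=\Gm\times\Spec\C[z]/(z^2)$. Their vanishing cycles are shifted local systems of rank two on $\Gm$. The first is trivial. The monodromy of the second has the primitive cube roots of unity as its eigenvalues. A change of orientation can only multiply the monodromy by $-1$, so the two DT sheaves are not isomorphic for any choice of orientations.

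In this example $\Delta$ is the curve $1-t+ty=0$, and $s_t$ fails to be d-critical for every $t\neq0,1$.
\end{ex}

\section{Hall algebras}

In this section we prove that parallel transport is multiplicative.

\subsection{Products and Hall induction}

A path that is admissible for pencils on $\cX$ and $\cX'$ is admissible for the pencil $s_t\boxplus s'_t$ on $\cX\times\cX'$. By Theorem \ref{thm:KPS}, it is also admissible for the pencil $u^*s_t$ on $\Grad\cX$.

\begin{prop}\label{prop:induction}
Let $(o_\tau)$ and $(o'_\tau)$ be orientations along $\gamma$ on $\cX$ and $\cX'$.
\begin{enumerate}
\item The orientations $o_\tau\boxtimes o'_\tau$ form an orientation along $\gamma$, and the Thom--Sebastiani isomorphisms identify $T_\gamma\boxtimes T_\gamma$ with $T_\gamma$.
\item The orientations $o_\tau^{\gr}$ form an orientation along $\gamma$, and
\[T_\gamma\circ\zeta_{s_0}=\zeta_{s_1}\circ\gr_!\ev^*(T_\gamma)[\delta].\]
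\end{enumerate}
\end{prop}
\begin{proof}
Both identities are equalities between morphisms of perverse sheaves, so they may be checked on a smooth cover.

(1) Given pencil charts $(U,F)$ and $(U',F')$, the function $F(x,t)+F'(x',t)$ defines a pencil chart of the product. Products of the families from Lemma \ref{lm:moser} relate such charts, which gives the statement about orientations.

Apply \eqref{eq:prod} to $F$ and $F'$, and then \eqref{eq:pull} to the diagonal $t=t'$. This gives a morphism between horizontal complexes on $X\times X'\times[0,1]$. Its restriction to each slice is the Thom--Sebastiani isomorphism, which therefore commutes with parallel transport.

(2) Both $T_\gamma$ and $\zeta$ are compatible with smooth pullback. So we may work near a fixed point of an affine $\Gm$-scheme $X$, in an invariant pencil chart $(U,F)$. Its fixed locus $(U^0,F^0)$ is a pencil chart of $X^0$.

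The sign local systems of the $o_\tau^{\gr}$ on $U^0$ are the slices of $o_U|_{X^0\times[0,1]}$. By the equivariant case of Lemma \ref{lm:moser}, their transition maps are continuous in $\tau$. So they form an orientation along $\gamma$.

Let $\Gm$ act trivially on the parameter $t$, and apply \eqref{eq:zeta} to the invariant function $F$ on $U\times\C$. We get
\[\zeta_F\colon(q\times id)_!(p\times id)^*\cF_F\longrightarrow\cF_{F^0}[-2r].\]
Pull this morphism back to $X^0\times[0,1]$. Its target is horizontal by Proposition \ref{prop:constant}.

For the source, note that the open set $\Omega$ of Proposition \ref{prop:constant} is invariant. It contains $(x,t)$ for $x\in X^0$ and $t$ on $\gamma$, so it contains $q^{-1}(x)\times\{t\}$. The function $F$ vanishes there, so the restriction of $\cF_F$ to this set is supported on $X\times\C$. Hence the source is obtained from the horizontal complex on $X\times[0,1]$ by a pullback and a proper direct image, and it is horizontal too.

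Finally, $\zeta_F$ is a composite of instances of \eqref{eq:pull} and of the trace map of $q\times id$. These commute with restriction to a slice, so $\zeta_F$ restricts to $\zeta_{f_t}$. Thus the $\zeta_{f_t}$ commute with parallel transport. Tensoring with the sign local systems finishes the proof.
\end{proof}

\subsection{Moduli stacks of objects}\label{sect:hall}

Let $\cM=\coprod_a\cM_a$ be a moduli stack of objects in an abelian category, decomposed into connected components. We make the usual assumptions needed to define a Hall product.
\begin{itemize}
\item Placing two objects in weights $0$ and $1$ identifies $\cM\times\cM$ with an open and closed substack of $\Grad\cM$. On this substack $u$ is the direct sum map $\oplus$.
\item For the stack of extensions $\cE_{a,b}=\gr^{-1}(\cM_a\times\cM_b)$, the map $\ev\colon\cE_{a,b}\to\cM_{a+b}$ is proper and representable.
\end{itemize}
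These hold for coherent sheaves on a projective variety, and for semistable sheaves with a fixed reduced Hilbert polynomial.

A d-critical structure is \defterm{additive} if $\oplus^*s=s\boxplus s$. An \defterm{orientation datum} is an orientation $o$ together with an isomorphism $\theta\colon o^{\gr}|_{\cM\times\cM}\cong o\boxtimes o$. Put
\[\cH(\cM,s,o)=\bigoplus_a H^\bullet_c(\cM_a,\varphi)^\vee.\]
Omitting shifts, the \defterm{Hall product} is dual to the composite
\begin{equation}\label{eq:coproduct}
H^\bullet_c(\cM_{a+b},\varphi)\xrightarrow{\ev^*}H^\bullet_c(\cE_{a,b},\ev^*\varphi)\xrightarrow{\ \zeta\ }H^\bullet_c(\cM_a\times\cM_b,\varphi)\cong H^\bullet_c(\cM_a,\varphi)\otimes H^\bullet_c(\cM_b,\varphi).
\end{equation}
The last isomorphism uses $\theta$, the Thom--Sebastiani isomorphism and the K\"unneth formula. For 3-Calabi--Yau categories with strong orientation data this product is associative \cite{KPS}. Our argument does not use associativity.

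\begin{thm}\label{thm:hall}
Let $s_0,s_1$ be additive d-critical structures on $\cM$, joined by an admissible path $\gamma$; such a path exists if $\cM$ is complete. Then $\gamma$ determines an equivalence $(o_0,\theta_0)\mapsto(o_1,\theta_1)$ between the groupoids of orientation data, and $T_\gamma$ induces an isomorphism of algebras
\[\cH(\cM,s_0,o_0)\cong\cH(\cM,s_1,o_1)\]
preserving the components and the cohomological grading.
\end{thm}
\begin{proof}
Additivity is a linear condition, so every $s_t$ is additive. By Proposition \ref{prop:orientations}, $o_0$ extends to an orientation $(o_\tau)$ along $\gamma$. By Proposition \ref{prop:induction}, both $(o_\tau^{\gr})$ and $(o_\tau\boxtimes o_\tau)$ are orientations along $\gamma$ on $\cM\times\cM$. Applying Proposition \ref{prop:orientations} to $\cM\times\cM$, we see that $\theta_0$ extends uniquely to an isomorphism $(\theta_\tau)$ between them. Restriction to $\tau=1$ gives the required functor, and the reversed path gives its inverse.

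The first map in \eqref{eq:coproduct} is natural in the sheaf, so it commutes with $T_\gamma$. The second commutes with $T_\gamma$ by Proposition \ref{prop:induction}(2). The change of orientation by $\theta$ commutes with $T_\gamma$ because it extends along $\gamma$. The Thom--Sebastiani isomorphism does so by Proposition \ref{prop:induction}(1), and the K\"unneth isomorphism is natural. Dualizing proves the theorem.
\end{proof}

\subsection{Quivers with potential}

Let $\widehat{\C Q}$ be the completion of the path algebra at its arrow ideal $\fm$. For a potential $W$, let $I(W)\subset\fm^2$ be the closed two-sided ideal generated by its cyclic derivatives, so that $\widehat{\Jac}(W)=\widehat{\C Q}/I(W)$.

For a dimension vector $d$, let $M_d$ be the space of representations, $G_d$ the group of changes of basis, and $N_d\subset M_d$ the nilpotent locus. The function $\Tr W$ vanishes on $N_d$. Up to shifts independent of $W$, we have
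\[\cH^{\nil}(Q,W)=\bigoplus_dH^\bullet_c([N_d/G_d],\cF_{\Tr W})^\vee.\]
The product of \cite[Section 7]{KoSo} is given by \eqref{eq:coproduct}, with $\zeta$ the morphism \eqref{eq:zeta} for the cocharacter whose fixed and attracting loci are the block diagonal and block triangular representations.

\begin{thm}\label{thm:quiver}
Suppose that an isomorphism $\widehat{\Jac}(W_1)\to\widehat{\Jac}(W_0)$ fixes the vertices and sends each arrow to the class of an element of $\C Q$. Then there is an isomorphism of algebras $\cH^{\nil}(Q,W_0)\cong\cH^{\nil}(Q,W_1)$ preserving dimension vectors and the cohomological grading.
\end{thm}
\begin{proof}
We first reduce to the case $I(W_0)=I(W_1)$. Lift the given isomorphism to an endomorphism $\Psi$ of $\C Q$ fixing the vertices and preserving $\fm$. Both ideals lie in $\fm^2$, so $\Psi$ is invertible on $\fm/\fm^2$. It is therefore an automorphism of $\widehat{\C Q}$. By \cite[Proposition 3.7]{DWZ},
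\[I(\Psi W_1)=\Psi(I(W_1))=I(W_0).\]
The map $\rho\mapsto\rho\circ\Psi$ of $M_d$ is $G_d$-equivariant and restricts to an automorphism of the formal neighborhood of $N_d$. In particular it is \'etale along $N_d$. It is compatible with the block triangular and block diagonal subspaces and the maps between them. So \eqref{eq:pull} identifies the Hall algebras of $W_1$ and $\Psi W_1$. We may thus assume that $I(W_0)=I(W_1)=I$.

Put $W_t=(1-t)W_0+tW_1$. Its cyclic derivatives lie in $I$. They generate $I$ as a closed ideal if and only if they span the finite-dimensional space $I/\overline{\fm I+I\fm}$. This holds for $t=0,1$, hence outside a finite set. Choose a path $\gamma$ from $0$ to $1$ avoiding that set.

Let $\rho\in N_d$. The universal representation over $\widehat\cO_{M_d,\rho}$ extends continuously to $\widehat{\C Q}$. The Jacobian ideal of $\Tr W_t$ is generated by the matrix entries of the cyclic derivatives of $W_t$. Ideals of $\widehat\cO_{M_d,\rho}$ are closed, so for $t$ on $\gamma$ this Jacobian ideal is generated by the matrix entries of all elements of $I$. It is therefore independent of $t$. By faithful flatness, the same holds in $\cO_{M_d,\rho}$.

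It follows that $F=\Tr W_t$ defines a pencil chart near every critical point in $N_d$, for every $d$ and for the same path $\gamma$. At the other points of $N_d$, both $\cF_F$ and $\cF_{\Tr W_t}$ vanish along $\gamma$. By Proposition \ref{prop:constant}, the pullback of $\cF_F$ to $[N_d/G_d]\times[0,1]$ is horizontal, with slices $\cF_{\Tr W_t}$.

The morphisms \eqref{eq:prod} and \eqref{eq:zeta} for $F$ are globally defined and equivariant. Nilpotent representations are closed under subobjects, quotients and extensions, so these morphisms restrict to the nilpotent loci. As in Proposition \ref{prop:induction}, they are morphisms of horizontal complexes whose slices define the Hall product for $W_t$. Parallel transport is therefore an isomorphism of algebras.
\end{proof}

\end{document}
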